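\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Der}{\operatorname{D}}
\newcommand{\perf}{\operatorname{perf}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rHom}{\operatorname{\mathbf{R}Hom}}
\newcommand{\Cone}{\operatorname{Cone}}
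\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\USdim}{\operatorname{\overline{Sdim}}}
\newcommand{\LSdim}{\operatorname{\underline{Sdim}}}
\newcommand{\op}{\textup{op}}

\begin{document}

\title{Lower Bounds for Serre Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth and proper differential graded algebras over an algebraically closed field of characteristic zero.
We show that those of upper Serre dimension less than one are precisely the algebras derived equivalent to path algebras of Dynkin quivers.
In particular, the upper Serre dimension is non-negative, as conjectured by Elagin--Lunts.
We also show that it bounds the lower Serre dimension of every admissible subcategory,
so that a fractionally Calabi--Yau component of the derived category of a smooth projective variety $X$ has dimension at most $\dim X$.
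Finally, it bounds the degrees of Hochschild homology, which answers a question of Kuznetsov--Perry in characteristic zero.
All three results follow from one vanishing theorem, which we prove with the Frobenius map of topological Hochschild homology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Dynkin quivers can be recognized by the speed of their Serre functors.
If $Q$ is a Dynkin quiver with Coxeter number $h$, then the Serre functor $\nu$ of $\perf(KQ)$ satisfies $\nu^h\cong[h-2]$; see \cite{MY}.
On average, it moves a complex by $1-\frac2h$ degrees.
For every other connected acyclic quiver, the average is $1$.
For an arbitrary smooth and proper differential graded algebra $A$, Elagin--Lunts \cite{EL}, building on \cite{DHKK}, define the \emph{upper} and \emph{lower Serre dimensions} $\USdim A$ and $\LSdim A$ as the speeds of the two ends of the complexes $\nu_A^n(A)$.
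For the derived category of a smooth projective variety, both equal the dimension of the variety.
Both equal $\frac mn$ if $A$ is fractionally Calabi--Yau of dimension $(m,n)$ or, more generally, Serre cyclotomic of dimension $(m,n)$ in the sense of Pfeifer \cite{Pf}.

Pfeifer determines the Serre cyclotomic algebras among graded path algebras and smooth graded gentle algebras.
Outside of such classes, little was known about what the number $\frac mn$ says about $A$, or even whether it can be negative.
We prove the following.

\begin{maintheorem}
Let $A\not\simeq0$ be a smooth and proper differential graded algebra over an algebraically closed field $K$ of characteristic zero.
\begin{enumerate}[label=(\Alph*)]
\item We have $\USdim A<1$ if and only if $A$ is derived Morita equivalent to $KQ$ for a disjoint union $Q$ of quivers of type $\mathbb A$, $\mathbb D$ and $\mathbb E$. In particular, $\USdim A\geq0$.
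\item Every non-zero admissible subcategory $\mathcal B\subseteq\perf(A)$ satisfies \[\LSdim\mathcal B\leq\USdim A.\]
\item We have $\HH_j(A)=0$ unless $|j|\leq\USdim A$, and $\HH^j(A)=0$ unless \[\LSdim A-\USdim A\leq j\leq2\USdim A.\]
\end{enumerate}
\end{maintheorem}

The non-negativity in (A) is part of \cite[Conjecture 5.9]{EL}.
Part (A) also confirms Elagin's expectation \cite{El} that the value $0$ occurs only in trivial cases.
The closest earlier result is due to Kikuta--Ouchi--Takahashi \cite{KOT}, see also Qiu \cite{Qi}.
They reach the same classification assuming a Bridgeland stability condition which is of Gepner type or has global dimension less than one.
We assume neither a stability condition nor a t-structure.

Neither Serre dimension is monotone under admissible embeddings, and Elagin--Lunts pose the problem of finding a substitute; see \cite{EL,El}.
Part (B) provides one, and it gives monotonicity in the usual sense for Serre cyclotomic algebras.
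Kuznetsov \cite{Ku1} used Hochschild homology to bound the dimension of a Calabi--Yau component of $\Der^b(\coh X)$ by $\dim X$.
Part (B) extends this to fractionally Calabi--Yau components, to which that argument does not apply.
The first statement of (C) was asked as a question by Kuznetsov--Perry \cite[Remark 1.8]{KP}.
The second one shows that smooth and proper Calabi--Yau algebras have no negative Hochschild cohomology.

In Section \ref{sec:bimodules}, we prove that a morphism from a faster bimodule to a slower one vanishes on Hochschild homology.
The idea is that the Frobenius map replaces a bimodule by its $p$-th tensor power, and for large $p$ the two powers live in disjoint ranges of degrees.
This is in the spirit of Raynaud's proof of Kodaira vanishing in \cite{DI}.
Our tools come from work on noncommutative Hodge-to-de Rham degeneration.
Lifts to the sphere spectrum are used by Kaledin--Konovalov--Magidson \cite{KKM} and discussed by Mathew \cite{Ma}.
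The Frobenius map with coefficients is studied by Lipshitz--Treumann \cite{LT}, Lawson \cite{La} and Krause--McCandless--Nikolaus \cite{KMN}.
In Section \ref{sec:serre}, we combine the vanishing theorem with the trace of Serre duality.
We obtain (C) in Section \ref{sec:hochschild} and (B) in Section \ref{sec:admissible}.
Part (A) needs an additional construction in Auslander--Reiten theory, which occupies Section \ref{sec:dynkin}.
In Section \ref{sec:cyclotomic}, we return to Serre cyclotomic algebras.

\subsection*{Setting}

Throughout, $K$ is an algebraically closed field of characteristic zero, $D=\Hom_K(-,K)$, and ``dg'' stands for ``differential graded''.
Modules are right modules and all tensor products are derived.
A dg algebra $A$ over a commutative ring $R$ is \emph{saturated} if it is smooth and proper, that is, perfect both over $A^e=A^\op\otimes_RA$ and over $R$.
In this case, a dg module or bimodule is perfect if and only if it is perfect over $R$.
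For a dg bimodule $M$, we write $M^n$ for its $n$-th tensor power over $A$, and $\HH(A,M)=A\otimes_{A^e}M$ for its Hochschild complex.
Base change is denoted by a subscript.

By a \emph{dg functor} $\perf(B)\to\perf(A)$ we mean the tensor product with a dg bimodule.
Morphisms of dg functors are morphisms in the derived category of bimodules.
We refer to \cite{Ke} for dg Morita theory.
For a complex $V$, we put $H_i(V)=H^{-i}(V)$ and
\[
\sup V:=\sup\{i\mid H_i(V)\neq0\},\qquad \inf V:=\inf\{i\mid H_i(V)\neq0\}.
\]
Thus $\sup V[1]=\sup V+1$, while $\sup0=-\infty$ and $\inf0=\infty$.

\section{Shifting numbers of bimodules}\label{sec:bimodules}

\begin{lemma}\label{lem:amplitude}
Let $A$ be a saturated dg algebra over a commutative ring $R$.
There is a constant $c\geq0$ such that, for every field $k$ over $R$ and all perfect $A_k$-bimodules $L$ and $L'$,
\begin{align*}
\sup\HH(A_k,L)&\leq\sup L+c, & \sup(L\otimes_{A_k}L')&\leq\sup L+\sup L'+c,\\
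\inf\HH(A_k,L)&\geq\inf L-c, & \inf(L\otimes_{A_k}L')&\geq\inf L+\inf L'-c.
\end{align*}
\end{lemma}
\begin{proof}
Choose $c$ such that the bimodule $A$ is a direct summand of a finite iterated extension of bimodules $A^e[j]$ with $|j|\leq c$.
Then $\HH(A_k,L)$ is built in the same way from the complexes $L[j]$.
Likewise, $L\otimes_{A_k}L'\simeq\HH(A_k,L'\otimes_kL)$ is built from the complexes $(L'\otimes_kL)[j]$.
\end{proof}

In particular, over a field, the sequence $\sup M^n+c$ is subadditive and the sequence $\inf M^n-c$ is superadditive.
Hence the following limits exist. They are studied in \cite{EL,FF}.

\begin{definition}
Let $A$ be a saturated dg algebra over a field and $M\in\perf(A^e)$.
The \emph{upper} and \emph{lower shifting numbers} of $M$ are
\[
s^+(M):=\lim_{n\to\infty}\frac{\sup M^n}{n}\qquad\text{and}\qquad s^-(M):=\lim_{n\to\infty}\frac{\inf M^n}{n}.
\]
\end{definition}

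For fixed $X,Y\in\perf(A)$, building $X$ and $Y$ from $A$ shows that
\begin{equation}\label{eq:objects}
\sup\rHom_A(X,Y\otimes_AM^n)\leq\sup M^n+O(1),
\end{equation}
and dually for $\inf$.
The same holds with any other generator in place of $A$, so shifting numbers are derived Morita invariant.

A \emph{pair} $(A,M)$ consists of an algebra $A$ and an $A$-bimodule $M$.
We call it \emph{saturated} if $A$ is saturated and $M$ is perfect.
A \emph{morphism} $(B,N)\to(A,M)$ consists of a morphism of algebras $B\to A$ and a morphism of $B$-bimodules $N\to M$.
The aim of this section is the following result.

\begin{theorem}\label{thm:vanishing}
Let $(B,N)\to(A,M)$ be a morphism of saturated pairs over $K$.
If $s^-(N)>s^+(M)$, then the induced map $\HH_*(B,N)\to\HH_*(A,M)$ is zero.
\end{theorem}

\subsection{Spreading out}

The definitions of saturated algebras and pairs also make sense for $\mathbb E_1$-algebras over an $\mathbb E_\infty$-ring spectrum $R$.
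For an ordinary ring $R$, they recover the dg notions; see \cite[Section 7.1]{Lu}.
We write $\bS$ for the sphere spectrum.
Since the higher stable homotopy groups of spheres are finite, $\bQ$ is the filtered colimit of the $\mathbb E_\infty$-rings $\bS[1/m]$.

\begin{lemma}\label{lem:spread}
Let $R$ be a filtered colimit of $\mathbb E_\infty$-rings $R_i$.
Every morphism of saturated pairs over $R$ is the base change of a morphism of saturated pairs over some $R_i$.
\end{lemma}
\begin{proof}
We use To\"en's theorem \cite{To} in its version for ring spectra \cite{KKM}.
It says that a saturated algebra over an $\mathbb E_\infty$-ring is a compact object in the $\infty$-category of algebras, and that a saturated $R$-algebra is the base change of a saturated $R_i$-algebra for some $i$.
Thus $A$ and $B$ descend, and by compactness so does the morphism $B\to A$ after increasing $i$.
Perfect modules descend along filtered colimits of rings, so $M$ and $N$ descend.
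Finally, $N\to M$ descends because $N$ is a compact $B$-bimodule.
\end{proof}

Call a morphism $(B,N)\to(A,M)$ of saturated pairs over a field \emph{bad} if $s^-(N)>s^+(M)$ and the induced map on Hochschild homology is non-zero.

\begin{lemma}\label{lem:generic}
Let $R$ be a noetherian subring of a field $F$.
Let $f\colon(B,N)\to(A,M)$ be a morphism of saturated pairs over $R$ such that $f_F$ is bad.
Then there are $0\neq r\in R$ and $n_1\geq1$ such that, for every field $k$ over $R[1/r]$, the morphism $f_k$ is bad and
\[
\inf\HH(B_k,N_k^n)>\sup\HH(A_k,M_k^n)\qquad\text{for all }n\geq n_1.
\]
\end{lemma}
\begin{proof}
Let $c$ be a constant as in Lemma \ref{lem:amplitude} for both $A$ and $B$.
Choose real numbers with $s^-(N_F)>s'>s>s^+(M_F)$, and then $n_0\geq1$ with
\[
\sup M_F^{n_0}+c\leq sn_0\qquad\text{and}\qquad\inf N_F^{n_0}-c\geq s'n_0.
\]
Consider the complexes $M^j$ and $N^j$ for $1\leq j\leq n_0$, together with the source, the target and the cone of $\HH(f)$.
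These are finitely many perfect complexes over $R$.
After inverting some $r\neq0$, their homology is free.
Their homology over $k$ then has the same graded dimension as over $F$.

A morphism of perfect complexes over a field vanishes on homology if and only if the total homology of its cone has the same dimension as that of its source and target together.
Hence $\HH_*(f_k)\neq0$.
Writing $n=qn_0+j$ with $1\leq j\leq n_0$, Lemma \ref{lem:amplitude} gives
\[
\sup M_k^n\leq q(\sup M_F^{n_0}+c)+\sup M_F^j\leq sn+b,
\]
and similarly $\inf N_k^n\geq s'n-b$, with a constant $b$ independent of $n$ and $k$.
Thus $f_k$ is bad.
By Lemma \ref{lem:amplitude}, any $n_1$ with $(s'-s)n_1>2(b+c)$ has the required property.
\end{proof}

\subsection{The Frobenius map}

In this subsection, $\otimes$ is the tensor product of spectra.
Let $p$ be a prime and $C_p$ the cyclic group of order $p$.
Let $(A,M)$ be a pair over $\bS$.
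Its topological Hochschild homology $\THH(A,M)$ is the realization of the cyclic bar construction $[q]\mapsto M\otimes A^{\otimes q}$.
Placing $p$ copies of $M$ on the circle instead of one gives a simplicial spectrum
\[
[q]\mapsto(M\otimes A^{\otimes q})^{\otimes p},
\]
on which $C_p$ acts by rotation.
We denote its realization by $U_p(A,M)$.
This is a spectrum with $C_p$-action, whose underlying spectrum is $\THH(A,M^p)$.

We need the following facts about the Tate construction $(-)^{tC_p}$ from \cite[Sections I.3 and III.1]{NS}.
It is exact and lax symmetric monoidal, and it vanishes on objects induced from the trivial group.
There is a natural map $V\to(V^{\otimes p})^{tC_p}$, the Tate diagonal, which for $V=\bS$ is the unit of the ring $\bS^{tC_p}$.
By \cite[Section 6]{KMN}, see also \cite{La}, the Tate diagonals in all simplicial degrees assemble to a \emph{Frobenius map}
\[
\THH(A,M)\to U_p(A,M)^{tC_p},
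\]
which is natural in the pair.
For $A=\bS$, it is the Tate diagonal of $M$.

Put $T:=\bF_p^{tC_p}$.
This is a non-zero $\mathbb E_\infty$-algebra over $\bF_p$, whose homotopy groups are the Tate cohomology groups of $C_p$.
Composing with the unit $\bS\to\bF_p$ and extending $T$-linearly, we obtain a natural map
\[
\varphi_{A,M}\colon T\otimes\THH(A,M)\to(\bF_p\otimes U_p(A,M))^{tC_p}.
\]
The next lemma is a variant of \cite[Section 13]{La}, and its proof follows the same pattern.

\begin{lemma}\label{lem:frobenius}
Let $(A,M)$ be a saturated pair over $\bS[1/m]$, and suppose that $p$ does not divide $m$.
Then $\varphi_{A,M}$ is an equivalence.
\end{lemma}
\begin{proof}
For any algebra $A$, the source of $\varphi_{A,M}$ is exact in $M$. We claim that the target is exact too.
A cofiber sequence $M'\to M\to M''$ induces a finite $C_p$-equivariant filtration of $U_p(A,M)$ by the number of factors taken from $M'$.
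The two outer graded pieces are $U_p(A,M')$ and $U_p(A,M'')$.
Every other piece is a direct sum indexed by non-constant words of length $p$ in $M'$ and $M''$.
As $p$ is prime, $C_p$ permutes these words freely.
So these pieces are induced, they remain so after tensoring with $\bF_p$, and their Tate constructions vanish.
This proves the claim.
It follows that the bimodules $M$ for which $\varphi_{A,M}$ is an equivalence form a thick subcategory.

Tensor products of $\bS[1/m]$-modules over $\bS[1/m]$ and over $\bS$ agree.
Since $M$ is perfect, we may therefore assume $M=A\otimes A$.
Write $V$ for the underlying spectrum of $A$.
The unit of $A$ and the map $\id\otimes1\colon V\to A\otimes A$ define a morphism of pairs
\[
(\bS,V)\to(A,A\otimes A).
\]
For every $n\geq1$, multiplying adjacent factors identifies $\THH(A,(A\otimes A)^n)$ with $V^{\otimes n}$, and this morphism induces the identity of $V^{\otimes n}$.
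Taking $n=1$ and $n=p$, we are reduced to the pair $(\bS,V)$.

As $V$ is perfect over $\bS[1/m]$, thickness reduces us to $(\bS,\bS[1/m])$.
Since $m$ is invertible in $\bF_p$, we may replace this pair by $(\bS,\bS)$.
Finally, $\varphi_{\bS,\bS}$ is the $T$-linear extension of the unit $\bS\to T$, which is the identity of $T$.
\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Suppose that there is a bad morphism over $K$.
By Lemma \ref{lem:spread}, it descends to a finitely generated $\bQ$-subalgebra $R\subseteq K$.
Take $r$ as in Lemma \ref{lem:generic} and reduce modulo a maximal ideal of $R[1/r]$.
This gives a bad morphism over a number field $k$.
Since $k$ is a direct factor of $k\otimes_\bQ k$, restriction of scalars to $\bQ$ preserves saturated pairs and does not change their Hochschild homology.
It does not change the tensor powers of the bimodules either.
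So there is a bad morphism over $\bQ$.

By Lemma \ref{lem:spread} again, it descends to a morphism $f\colon(B,N)\to(A,M)$ of saturated pairs over some $\bS[1/m]$.
Apply Lemma \ref{lem:generic} to the base change of $f$ to $\bZ[1/m]$, and choose a prime $p\geq n_1$ such that $\bF_p$ is an algebra over $\bZ[1/m][1/r]$.
Base change of the bar constructions gives
\[
\bF_p\otimes\THH(A,M^n)\simeq\HH(A_{\bF_p},M_{\bF_p}^n),
\]
and similarly for $(B,N)$. Hence:
\begin{enumerate}[label=(\roman*)]
\item the map $\bF_p\otimes\THH(B,N)\to\bF_p\otimes\THH(A,M)$ is non-zero on homotopy groups;
\item $\inf(\bF_p\otimes U_p(B,N))>\sup(\bF_p\otimes U_p(A,M))$.
\end{enumerate}
Consider the commutative square
\[
\begin{tikzcd}[column sep=1.5cm]
T\otimes\THH(B,N)\ar[r,"\varphi_{B,N}"]\ar[d] & (\bF_p\otimes U_p(B,N))^{tC_p}\ar[d]\\
T\otimes\THH(A,M)\ar[r,"\varphi_{A,M}"] & (\bF_p\otimes U_p(A,M))^{tC_p}.
\end{tikzcd}
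\]
On homotopy groups, the left map is obtained from the map in (i) by applying $\pi_*(T)\otimes_{\bF_p}-$, so it is non-zero.
The bottom map is an equivalence by Lemma \ref{lem:frobenius}.
On the other hand, $\bF_p\otimes U_p(f)$ is a morphism of $\bF_p$-module spectra with $C_p$-action, that is, a morphism in $\Der(\bF_p[C_p])$.
By (ii) and the standard t-structure on this category, it is zero.
So the right map is zero, a contradiction.
\end{proof}

We shall apply the theorem to functors.
For a saturated pair $(A,M)$ over $K$, abbreviate $MX:=X\otimes_AM$.
Then $(X,X')\mapsto\rHom_A(X,MX')$ is a bimodule over the dg category of perfect $A$-modules.
By Morita invariance, its Hochschild complex computes $\HH(A,M)$, and the same is true on any full dg subcategory containing a generator.
In particular, every morphism $g\colon X\to MX$ in $\perf(A)$ has a class $[g]\in\HH_0(A,M)$.

Let $(B,N)$ be another saturated pair, $\Phi\colon\perf(B)\to\perf(A)$ a dg functor, and $\eta\colon\Phi N\to M\Phi$ a morphism of dg functors.
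Applying $\Phi$ to Hochschild chains and composing with $\eta$ defines a map
\[
(\Phi,\eta)_*\colon\HH_*(B,N)\to\HH_*(A,M).
\]
It sends the class of $g\colon Y\to NY$ to $[\eta_Y\Phi(g)]$.
These maps are compatible with composition.

\begin{corollary}\label{cor:functor}
If $s^-(N)>s^+(M)$, then $(\Phi,\eta)_*=0$.
\end{corollary}
\begin{proof}
The object $G=A\oplus\Phi B$ generates $\perf(A)$.
Hence $A'=\rHom_A(G,G)$ and $M'=\rHom_A(G,MG)$ form a saturated pair with the same shifting numbers and Hochschild homology as $(A,M)$.
Similarly, we may replace $(B,N)$ by $(K\times B,N)$, where the first factor acts on $N$ by zero.
Now $\Phi$ and $\eta$ define a morphism of pairs $(K\times B,N)\to(A',M')$ which induces $(\Phi,\eta)_*$, and Theorem \ref{thm:vanishing} applies.
\end{proof}

\section{Serre dimension}\label{sec:serre}

From now on, $A\not\simeq0$ is a saturated dg algebra over $K$.
The bimodule $DA$ is invertible with inverse $A^!=\rHom_{A^e}(A,A^e)$, and $\nu_A=-\otimes_ADA$ is a Serre functor on $\perf(A)$; see \cite{Sh}.
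The Serre dimensions of \cite{EL} are
\[
\USdim A=s^+(DA)\qquad\text{and}\qquad\LSdim A=s^-(DA).
\]
Serre duality identifies $\rHom_A(X,\nu_AX')$ with $D\rHom_A(X',X)$.
Evaluation at identity morphisms therefore defines a functional
\[
\tr_A\colon\HH_0(A,DA)\to K.
\]
For $f\colon X\to Y$ and $g\colon Y\to\nu_AX$, the Serre pairing of $f$ and $g$ is
\begin{equation}\label{eq:cyclic}
\tr_A[gf]=\tr_A[\nu_A(f)g].
\end{equation}
For every bimodule $M$, the tensor-hom adjunction gives an isomorphism
\begin{equation}\label{eq:dual}
\Hom_{\Der(A^e)}(M,DA)\xrightarrow{\ \sim\ }D\HH_0(A,M),\qquad\beta\mapsto\tr_A\circ(\id,\beta)_*.
\end{equation}

We will compare $A$ with the path algebra $H_n$ of the linearly oriented quiver of type $\mathbb A_n$.
Let $P_1\to\dots\to P_n$ be the chain of inclusions of its indecomposable projective modules.
Both Serre dimensions of $H_n$ equal $\frac{n-1}{n+1}$ by \cite{MY}.
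A dg functor $\Phi\colon\perf(B\otimes_KH_n)\to\perf(A)$ amounts to a chain $\Phi_1\to\dots\to\Phi_n$ of $B$-$A$-bimodules, where $\Phi_i=\Phi(-\otimes_KP_i)$.
For two such chains, $\rHom(\Phi,\Phi')$ is the fiber of the difference map
\[
\prod_{i\leq n}\rHom(\Phi_i,\Phi_i')\to\prod_{i<n}\rHom(\Phi_i,\Phi'_{i+1}).
\]
This gives the following \emph{lifting property}: any family of morphisms $\Phi_i\to\Phi_i'$ which commutes with the chains in the derived category comes from a morphism of dg functors $\Phi\to\Phi'$.

\subsection{Hochschild homology and cohomology}\label{sec:hochschild}

\begin{theorem}\label{thm:hochschild}
Let $M\in\perf(A^e)$. Then $\HH_j(A,M)=0$ for all $j<s^-(M)-\USdim A$.
In particular,
\begin{enumerate}[label=(\roman*)]
\item $\HH_j(A)=0$ unless $|j|\leq\USdim A$;
\item $\HH^j(A)=0$ unless $\LSdim A-\USdim A\leq j\leq2\USdim A$.
\end{enumerate}
\end{theorem}
\begin{proof}
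By (\ref{eq:dual}), every functional on $\HH_j(A,M)=\HH_0(A,M[-j])$ has the form $\tr_A\circ(\id,\beta)_*$ for some $\beta\colon M[-j]\to DA$.
Since $s^-(M[-j])=s^-(M)-j>s^+(DA)$, it vanishes by Theorem \ref{thm:vanishing}.

For (i), take $M=A$ and use the duality $\HH_j(A)\cong D\HH_{-j}(A)$ from \cite{Sh}.
For the lower bound in (ii), take $M=DA$ and note that
\[
\HH^j(A)\cong\Hom_{\Der(A^e)}(DA[-j],DA)\cong D\HH_j(A,DA).
\]
For the upper bound, take $M=A^!$.
We have $\HH^j(A)\cong\HH_{-j}(A,A^!)$ by smoothness.
Serre duality gives $\rHom_A(A,\nu_A^{-n}A)\simeq D\rHom_A(A,\nu_A^{n+1}A)$, and hence $s^-(A^!)=-\USdim A$.
\end{proof}

\begin{proposition}\label{prop:reduced}
If $\USdim A-\LSdim A<\frac13$, then $\HH^0(A)$ is a product of copies of $K$.
\end{proposition}
\begin{proof}
The algebra $\HH^0(A)$ is commutative and finite-dimensional.
So it suffices to show that a bimodule morphism $\beta\colon A\to A$ with $\beta^2=0$ vanishes.
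The endomorphisms $\beta\otimes_ADA$ and $DA\otimes_A\beta$ of $DA$ both equal $\gamma:=D\beta$, and $\gamma^2=0$.

Put $B=A\otimes_KH_2$, and let $\Phi\colon\perf(B)\to\perf(A)$ be given by the chain $\beta\colon A\to A$.
The Serre functor of $H_2$ sends $a\colon P_1\to P_2$ to $P_2\to\Cone(a)$.
Hence $\Phi\nu_B$ is the chain $DA\to\Cone(\gamma)$, whereas $\nu_A\Phi$ is the chain $\gamma\colon DA\to DA$.
As $\gamma^2=0$, the morphism $\gamma$ factors through $DA\to\Cone(\gamma)$.
The lifting property yields $\eta\colon\Phi\nu_B\to\nu_A\Phi$ whose first component is the identity of $DA$.
Since $s^-(DB)=\LSdim A+\frac13>s^+(DA)$, Corollary \ref{cor:functor} gives $(\Phi,\eta)_*=0$.

Now let $\Psi=-\otimes_KP_1\colon\perf(A)\to\perf(B)$, and let $\zeta\colon\Psi\nu_A\to\nu_B\Psi$ be induced by $a$.
The composite of $(\Psi,\zeta)$ and $(\Phi,\eta)$ is $(\id,\gamma)$.
Thus $(\id,\gamma)_*=0$, and (\ref{eq:dual}) shows $\gamma=0$.
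\end{proof}

\subsection{Admissible subcategories}\label{sec:admissible}

\begin{theorem}\label{thm:monotone}
Let $B\not\simeq0$ be saturated and $\Phi\colon\perf(B)\to\perf(A)$ a dg functor.
Suppose that
\[
\iota\colon B\to E:=\rHom_A(\Phi B,\Phi B)
\]
is a split monomorphism in $\Der(B^e)$; for example, $\Phi$ is fully faithful.
Then $\LSdim B\leq\USdim A$.
\end{theorem}
\begin{proof}
Let $\rho$ be a retraction of $\iota$.
By adjunction, the morphism of $B$-bimodules
\[
D\rho\colon DB\to DE\simeq\rHom_A(\Phi B,\nu_A\Phi B)
\]
corresponds to a morphism $\eta\colon\Phi\nu_B\to\nu_A\Phi$.
The map $(\Phi,\eta)_*$ is the composite
\[
\HH_*(B,DB)\xrightarrow{D\rho}\HH_*(B,DE)\to\HH_*(E,DE)\to\HH_*(A,DA).
\]
The pullback of $\tr_A$ to $\HH_0(B,DE)$ is evaluation at $1\in E$, so it equals $\tr_B\circ(\id,D\iota)_*$.
As $D\iota\circ D\rho=\id$, we get $\tr_A\circ(\Phi,\eta)_*=\tr_B$.
This functional is non-zero, since it corresponds to $\id_{DB}$ under (\ref{eq:dual}).
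Corollary \ref{cor:functor} now gives $s^-(DB)\leq s^+(DA)$.
\end{proof}

Admissible subcategories of $\perf(A)$ and derived categories of smooth projective varieties are perfect derived categories of saturated dg algebras; see \cite{Or}.
So Theorem \ref{thm:monotone} contains part (B) of the theorem in the introduction.
As both Serre dimensions of $\Der^b(\coh X)$ equal $\dim X$ by \cite[Lemma 5.6]{EL}, it also gives the following.

\begin{corollary}\label{cor:variety}
Let $X$ be a smooth projective variety over $K$ and $\mathcal B\subseteq\Der^b(\coh X)$ a non-zero admissible subcategory.
Then $\LSdim\mathcal B\leq\dim X$.
In particular, if $\mathcal B$ is fractionally Calabi--Yau of dimension $(m,n)$, then $\frac mn\leq\dim X$.\qed
\end{corollary}

\begin{example}
Let $Y\subseteq\bP^n$ be a smooth hypersurface of degree $d$ with $3\leq d\leq n$.
Its residual category $\mathcal R_Y$ is fractionally Calabi--Yau with Serre dimension $(n+1)(d-2)/d$; see \cite{Ku2}.
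If $2d>n+1$, this number exceeds $\dim Y-2$.
Hence $\mathcal R_Y$ is not an admissible subcategory of $\Der^b(\coh X)$ for any smooth projective $X$ with $\dim X\leq\dim Y-2$.
This is the categorical condition in Kuznetsov's conjectural approach to irrationality \cite{Ku1}; it does not by itself prove that $Y$ is irrational.
\end{example}

\begin{example}
For a smooth intersection $Y$ of a smooth quadric and a cubic in $\bP^5$, Kuznetsov--Perry \cite[Section 1.4]{KP} exhibit an admissible subcategory $\mathcal A_Y\subseteq\mathcal R_Y$ with
\[
\LSdim\mathcal R_Y=2,\qquad\USdim\mathcal R_Y=\tfrac73=\LSdim\mathcal A_Y,\qquad\USdim\mathcal A_Y=3.
\]
Here both Serre dimensions increase on passing to the subcategory, and the inequality of Theorem \ref{thm:monotone} is an equality.
\end{example}

\subsection{Serre dimension less than one}\label{sec:dynkin}

The category $\perf(A)$ is Hom-finite and Krull--Schmidt.
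It has Auslander--Reiten triangles, with translation $\tau=\nu_A[-1]$; see \cite{RV}.
We freely use the description of irreducible morphisms as components of the maps in these triangles \cite[Chapter I.4]{Hap}.

Let $n\geq2$, and suppose we are given indecomposable objects $X_1,\dots,X_n$ with the following property:
\begin{equation}\label{eq:path}
\parbox{.8\textwidth}{the $X_i$ lie in pairwise different $\tau$-orbits, and for each $i<n$ there is an irreducible morphism $X_i\to X_{i+1}$.}
\end{equation}
We will construct a functor $\perf(H_n)\to\perf(A)$ which need not be fully faithful, but to which Corollary \ref{cor:functor} still applies.
The construction resembles the ladders of \cite{Iy}.

Put $X_{n+1}:=0$ and $Z_i:=\tau^{-1}X_i$.
Given morphisms $a_j\colon X_j\to X_{j+1}$ for $j\leq i$, we fix chain maps representing them and put $Q_i:=\Cone(a_i\cdots a_1)$.
We obtain triangles
\[
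X_1\to X_{i+1}\xrightarrow{\pi_i}Q_i\xrightarrow{\partial_i}X_1[1].
\]
For $i\geq2$, the map $a_i$ induces $q_i\colon Q_{i-1}\to Q_i$ with $q_i\pi_{i-1}=\pi_ia_i$ and $\partial_iq_i=\partial_{i-1}$.

\begin{lemma}\label{lem:ladder}
There are morphisms $a_i\colon X_i\to X_{i+1}$ and $\theta_i\colon Z_i\to Q_i$ for $1\leq i\leq n$ such that
\[
\theta_i\circ\tau^{-1}(a_{i-1})=q_i\circ\theta_{i-1}\qquad\text{for }2\leq i\leq n,
\]
and such that $\partial_1\theta_1\colon Z_1\to X_1[1]$ is the connecting morphism of an Auslander--Reiten triangle.
\end{lemma}
\begin{proof}
We construct $a_i$ and $\theta_i$ by induction, with three additional properties:
\begin{enumerate}[label=(\alph*)]
\item $a_i$ is irreducible if $i<n$.
\item $\pi_i$ factors through $\theta_i$.
\item If $W$ is indecomposable and not isomorphic to any of $Z_1,\dots,Z_{i-1}$, then $\partial_i\theta_if=0$ for every non-isomorphism $f\colon W\to Z_i$.
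\end{enumerate}
In step $i$, we use an Auslander--Reiten triangle
\[
X_i\xrightarrow{u}E\xrightarrow{v}Z_i\xrightarrow{w}X_i[1].
\]

For $i=1$, choose a split epimorphism $\sigma\colon E\to X_2$ and put $a_1:=\sigma u$.
Complete $(\id,\sigma)$ to a morphism of triangles.
This gives $\theta_1$ with $\theta_1v=\pi_1\sigma$ and $\partial_1\theta_1=w$, and (a)--(c) follow.

Let $i\geq2$, and abbreviate $Z=Z_{i-1}$, $\theta=\theta_{i-1}$ and $\pi=\pi_{i-1}$.
By (a), the morphism $\tau^{-1}(a_{i-1})\colon Z\to Z_i$ is irreducible.
So there is a decomposition $E=Z\oplus E'$ with $v|_Z=\tau^{-1}(a_{i-1})$.
Write $u'\colon X_i\to Z$ and $u''\colon X_i\to E'$ for the components of $u$.
We claim that, after composing $u$ with an automorphism of $X_i$, there is a morphism $\rho\colon E\to Z$ with
\begin{equation}\label{eq:rho}
\rho|_Z=\id_Z\qquad\text{and}\qquad\theta\rho u=\pi.
\end{equation}

By (b), we have $\pi=\theta b$ for some $b\colon X_i\to Z$.
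Since $X_i\not\cong Z$, the morphism $b$ factors through $u$.
As $K$ is algebraically closed, we can write
\[
b=(\lambda+r)u'+\rho'u''
\]
with $\lambda\in K$, a radical endomorphism $r$ of $Z$, and $\rho'\colon E'\to Z$.
By (\ref{eq:path}), property (c) for $i-1$ applies to both $r$ and $u'$.
Hence $\theta r=\pi s$ and $\theta u'=\pi e$ for some $s\colon Z\to X_i$ and $e\in\End(X_i)$.
For every $\mu\in K$, we find
\[
\theta(\mu u'+\rho'u'')=\pi g_\mu,\qquad\text{where}\quad g_\mu:=1-su'+(\mu-\lambda)e.
\]
The endomorphism $su'$ factors through $Z$, so it lies in the radical of the local algebra $\End(X_i)$.
Therefore $g_\mu$ is invertible for all but at most one $\mu$.
Choose such a $\mu\neq0$, put $\rho:=(\id_Z,\mu^{-1}\rho')$, and replace $u$ by $\mu ug_\mu^{-1}$.
This leaves $v$ unchanged and proves (\ref{eq:rho}).

If $i<n$, then $X_{i+1}$ is a direct summand of $E$ which is not isomorphic to $Z$.
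So there is a split epimorphism $\sigma\colon E\to X_{i+1}$ with $\sigma|_Z=0$.
If $i=n$, take $\sigma=0$.
Put $a_i:=\sigma u$, so that (a) holds.
By (\ref{eq:rho}), we have $(q_i\theta\rho-\pi_i\sigma)u=q_i\pi-\pi_ia_i=0$.
Hence there is $\theta_i\colon Z_i\to Q_i$ with
\[
\theta_iv=q_i\theta\rho-\pi_i\sigma.
\]
Restricting this equation to $Z$ gives $\theta_i\tau^{-1}(a_{i-1})=q_i\theta$, as required.

The morphism $(\rho,\sigma)\colon E\to Z\oplus X_{i+1}$ is a split epimorphism.
So there is $\kappa\colon X_{i+1}\to E$ with $\rho\kappa=0$ and $\sigma\kappa=-\id$.
Then $\theta_iv\kappa=\pi_i$, which proves (b).
Finally, let $f\colon W\to Z_i$ be as in (c).
Then $f=vf'$ for some $f'$, and $\partial_i\theta_if=\partial_{i-1}\theta\rho f'$.
Since $W\not\cong Z$, the morphism $\rho f'\colon W\to Z$ is not invertible.
So this composite vanishes by (c) for $i-1$.
\end{proof}

\begin{proposition}\label{prop:path}
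If $\perf(A)$ contains objects $X_1,\dots,X_n$ as in \textup{(\ref{eq:path})}, then $\USdim A\geq\frac{n-1}{n+1}$.
\end{proposition}
\begin{proof}
Write $H=H_n$ and $P_{n+1}=0$.
Choose $a_i$ and $\theta_i$ as in Lemma \ref{lem:ladder}, and let $\Phi\colon\perf(H)\to\perf(A)$ be given by the chain $X_1\to\dots\to X_n$ of the $a_i$.

We have $\tau_H^{-1}P_i\cong\Cone(P_1\to P_{i+1})$ for $1\leq i\leq n$.
The canonical morphisms between consecutive cones are non-zero elements of one-dimensional Hom spaces.
By the lifting property, the chain of these cones therefore represents the dg functor $\tau_H^{-1}$.
So $\Phi\tau_H^{-1}$ is the chain $Q_1\to\dots\to Q_n$, while $\tau_A^{-1}\Phi$ is the chain $Z_1\to\dots\to Z_n$.
By the lifting property again, the $\theta_i$ come from a morphism of dg functors $\tau_A^{-1}\Phi\to\Phi\tau_H^{-1}$.
Shifting it by $[-1]$ and composing with $\nu_A$ on the left and $\nu_H$ on the right, we get
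\[
\eta\colon\Phi\nu_H\to\nu_A\Phi.
\]

Let $Y=\Cone(P_1\to P_2)\cong\tau_H^{-1}P_1$, and let $g\colon Y\to P_1[1]\cong\nu_HY$ be the connecting morphism.
Then $\Phi(g)=\partial_1$.
By construction, $\eta_Y=\nu_A(\theta_1)\circ j$ for an isomorphism $j\colon X_1[1]\to\nu_AZ_1$.
Using (\ref{eq:cyclic}), we obtain
\[
\tr_A\bigl((\Phi,\eta)_*[g]\bigr)=\tr_A[\nu_A(\theta_1)j\partial_1]=\tr_A[j\partial_1\theta_1].
\]
Recall that $\partial_1\theta_1$ is the connecting morphism of an Auslander--Reiten triangle.
Under Serre duality, $j\partial_1\theta_1$ is therefore a non-zero functional on $\End(Z_1)$ which vanishes on the radical.
The radical has codimension one, so the value of this functional at the identity is non-zero.
Thus $(\Phi,\eta)_*\neq0$, and Corollary \ref{cor:functor} gives $\frac{n-1}{n+1}=s^-(DH)\leq s^+(DA)$.
\end{proof}

\begin{theorem}\label{thm:dynkin}
We have $\USdim A<1$ if and only if $A$ is derived Morita equivalent to $KQ$ for a finite disjoint union $Q$ of quivers of type $\mathbb A$, $\mathbb D$ and $\mathbb E$.
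In this case $\USdim A=1-\frac2h$, where $h$ is the largest Coxeter number of a component of $Q$.
\end{theorem}
\begin{proof}
The ``if'' part and the formula follow from \cite{MY}.
Suppose $\USdim A<1$.
Let $X\in\perf(A)$ be indecomposable, and let $\Gamma$ be its component in the Auslander--Reiten quiver, regarded as a translation quiver.

We first show that $\Gamma$ has finitely many $\tau$-orbits.
Join two orbits by an edge if there is an irreducible morphism between some of their members.
This defines a connected and locally finite graph.
If it were infinite, it would contain arbitrarily long paths without repeated vertices.
An irreducible morphism $Y'\to Y$ gives rise to one from $Y$ to $\tau^{-1}Y'$.
So every member of an orbit has an irreducible morphism to some member of any adjacent orbit.
Hence (\ref{eq:path}) could be satisfied for all $n$, and Proposition \ref{prop:path} would give $\USdim A\geq1$.

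Next, (\ref{eq:objects}) and $\USdim A<1$ show that $\sup\rHom_A(Y,\tau^jY')\to-\infty$ as $j\to\infty$, for all $Y,Y'\in\perf(A)$.
For fixed $Y$ and $j\gg0$, we thus have
\[
\Hom(X,\tau^jY)=0\qquad\text{and}\qquad\Hom(X,\tau^{-j}Y)\cong D\Hom(Y,\tau^{j+1}X[1])=0.
\]
Consequently, the set $\mathcal S$ of all $Y\in\Gamma$ with $\Hom(X,Y)\neq0$ is finite.

Suppose there is a non-zero morphism $X\to W$ to an indecomposable $W\notin\Gamma$.
Factor it repeatedly through left almost split morphisms.
For every $l$, this produces a chain of irreducible morphisms $X=Y_0\to\dots\to Y_l$ in $\Gamma$ and a morphism $Y_l\to W$ with non-zero composite.
All $Y_i$ lie in $\mathcal S$.
For large $l$, this contradicts the nilpotency of the radical of $\End(\bigoplus_{Y\in\mathcal S}Y)$.
So $X$ has non-zero morphisms to only finitely many indecomposables, up to isomorphism.

Apply this to the indecomposable summands of $A$.
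Every non-zero object has a shift which receives a non-zero morphism from $A$.
Hence $\perf(A)$ has only finitely many indecomposables up to shift.

We conclude with Hanihara's classification of $[1]$-finite triangulated categories \cite{Han}.
It concerns Hom-finite, idempotent complete, algebraic triangulated categories over an algebraically closed field.
If such a category has finitely many indecomposables up to shift, and $\Hom(Y,Y'[j])=0$ for almost all $j$ for any two objects $Y,Y'$, then it is equivalent to $\perf(KQ)$ with $Q$ as in the statement.
Thus $\perf(A)$ has a tilting object with endomorphism algebra $KQ$, and $A$ is derived Morita equivalent to $KQ$.
\end{proof}

Since $h\geq2$, with equality only in type $\mathbb A_1$, we obtain the following.

\begin{corollary}
We have
\[
\USdim A\in\{0,\tfrac13,\tfrac12,\tfrac35,\dots,1-\tfrac2h,\dots\}\cup[1,\infty).
\]
The value $0$ occurs if and only if $A$ is derived Morita equivalent to a product of copies of $K$.\qed
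\end{corollary}

\subsection{Serre cyclotomic algebras}\label{sec:cyclotomic}

Let $m,n\in\bZ$ with $n\neq0$, and put $L=(DA)^{-n}[m]$.
Following \cite{Pf}, the algebra $A$ is \emph{Serre cyclotomic} of dimension $(m,n)$ if there are bimodule morphisms $f_1,\dots,f_l\colon A\to L$ such that $C_l\simeq0$, where
\[
C_0:=A\qquad\text{and}\qquad C_{i+1}:=\Cone(f_{i+1})\otimes_AC_i.
\]
For $l=1$, this is the fractional Calabi--Yau property.
Both Serre dimensions of such an algebra equal $\frac mn$; compare \cite[Corollary 2.3]{Pf}.
Indeed, there are triangles
\[
L^j\otimes_AC_i\to L^{j+1}\otimes_AC_i\to L^j\otimes_AC_{i+1}\to(L^j\otimes_AC_i)[1].
\]
By descending induction on $i$, the homology of $L^j\otimes_AC_i$ lies in an interval independent of $j\in\bZ$.
For $i=0$, this gives the assertion.

\begin{corollary}
Let $A$ be saturated and Serre cyclotomic of dimension $(m,n)$, and put $d=\frac mn$.
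\begin{enumerate}[label=(\roman*)]
\item We have $d\geq0$. If $d<1$, then $A$ is derived Morita equivalent to a product of path algebras of Dynkin quivers with Coxeter number $\frac2{1-d}$.
\item If $B\not\simeq0$ is saturated and Serre cyclotomic of dimension $(m',n')$, and there is a fully faithful dg functor $\perf(B)\to\perf(A)$, then $\frac{m'}{n'}\leq d$.
\item We have $\HH_j(A)=0$ unless $|j|\leq d$, and $\HH^j(A)=0$ unless $0\leq j\leq2d$. The algebra $\HH^0(A)$ is a product of copies of $K$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorems \ref{thm:dynkin}, \ref{thm:monotone} and \ref{thm:hochschild} and Proposition \ref{prop:reduced}, using $\LSdim A=\USdim A=d$.
\end{proof}

In \cite{Pf}, the integer $l$ bounds the complexity of the trivial extension algebra.
The Serre dimension detects when that algebra is representation-finite.

\begin{corollary}
Let $A$ be a finite-dimensional $K$-algebra of finite global dimension.
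Then $A\ltimes DA$ is representation-finite if and only if $\USdim A<1$.
\end{corollary}
\begin{proof}
The algebra $A$ is saturated, since $K$ is algebraically closed.
By \cite{AHR} and \cite{Hap}, its trivial extension is representation-finite if and only if $A$ is derived equivalent to a product of path algebras of Dynkin quivers.
Now apply Theorem \ref{thm:dynkin}.
\end{proof}

\begin{remark}
Smoothness cannot be dropped, since the graded algebra $K[x]/(x^2)$ is Calabi--Yau of dimension $\deg x$, which can be any integer.
Characteristic zero is used only in the proof of Theorem \ref{thm:vanishing}, and we do not know whether the results hold in positive characteristic.
We also do not classify the algebras with $\USdim A=1$.
\end{remark}

\end{document}
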